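\documentclass{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem*{MainTheorem}{Main Theorem}
\newtheorem{Theorem}[equation]{Theorem}
\newtheorem{Proposition}[equation]{Proposition}
\newtheorem{Lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{Example}[equation]{Example}
\renewcommand{\labelenumi}{(\alph{enumi})}
\renewcommand{\labelenumii}{(\roman{enumii})}
\newcommand\C{\mathbb C}
\newcommand\Z{\mathbb Z}
\newcommand\F{\mathbb F}
\newcommand\g{\mathfrak g}
\newcommand\h{\mathfrak h}
\newcommand\m{\mathfrak m}
\newcommand\n{\mathfrak n}
\newcommand\p{\mathfrak p}
\newcommand\fa{\mathfrak a}
\newcommand\ft{\mathfrak t}
\newcommand\Op{\mathcal O^{\mathfrak p}}
\newcommand\Jac{\mathcal J}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}

\begin{document}
\title{Blocks of Harish-Chandra modules}
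\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the blocks of the category of Harish-Chandra modules of a real
reductive group, linear or not, at every infinitesimal character.
\end{abstract}

\maketitle

\section{Introduction}

This paper determines when two irreducible Harish-Chandra modules belong to the
same block. We allow any real reductive group $G$ in Harish-Chandra's class, so
$G$ may be disconnected and it may be a non-linear finite cover. The
infinitesimal character may be singular.

All linkage turns out to come from two sources. The first is the Weyl group of
the restricted root system. The second is the set of non-zero coefficients in
Jantzen's sum formula for the generalised Verma modules attached to a minimal
parabolic subgroup of~$G$. At singular infinitesimal characters terms in this
formula cancel, and this can break a block into pieces. Among the classical
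groups we find that this happens only for $\mathfrak{so}(p,q)$, with $p+q$ odd,
and for $\mathfrak{sp}(p,q)$, and that the pieces are told apart by a parity.

Our proof uses neither the Langlands classification nor Kazhdan--Lusztig--Vogan
theory, which is why singular and non-linear cases need no separate treatment.
We separate blocks using Jacquet modules. To link principal series we deform
them along a line. The projection onto a block then becomes an element of the
centre of the enveloping algebra divided by a power of the deformation
parameter. In this form it can be transferred to generalised Verma modules
(Lemma~\ref{transfer}).

We need some notation to state the result. Let $K$ be a maximal compact subgroup
of~$G$ and let $P=MAN$ be a minimal parabolic subgroup, with $M\subseteq K$.
Gothic letters denote complexified Lie algebras, except in the names of real
forms. A \textbf{Harish-Chandra module} is a $(\g,K)$-module of finite length.
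The \textbf{blocks} are the classes of irreducible Harish-Chandra modules under
the equivalence relation generated by the non-vanishing of $\Ext^1$ in this
category.

Let $\Lambda$ be the set of isomorphism classes of irreducible finite dimensional
representations of $MA$. For $\chi\in\Lambda$ let $I(\chi)$ be the
\textbf{principal series} module given by normalised induction from~$P$. Every
irreducible Harish-Chandra module embeds in some $I(\chi)$, and all composition
factors of $I(\chi)$ lie in one block (Lemma~\ref{one block}). So the problem is
to decide when two principal series are in the same block.

Fix a Cartan subalgebra $\ft$ of $\m$ which is defined over $\mathbb R$, and set
$\h=\ft\oplus\fa$ and $H=Z_G(\h)$. Let $\Phi\supseteq\Phi_M$ be the roots of $\h$
in $\g$ and in $\m$, with Weyl groups $W\supseteq W_M$, and let $Q=\Z\Phi$. Choose
positive roots $\Phi^+$ containing the roots of~$\n$, and let $\rho_M$ be half
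the sum of the roots in $\Phi_M^+$. The group $W_0=N_K(\fa)/M$ acts on~$\Lambda$.
For $\chi\in\Lambda$ let $\lambda(\chi)$ be the highest weight of $\chi$ plus
$\rho_M$. This is the infinitesimal character of $I(\chi)$ and it belongs to
$$\h^*_+=\{\lambda\in\h^*\mid\langle\lambda,\beta^\vee\rangle\in\Z_{>0}
          \text{ for all }\beta\in\Phi_M^+\}.$$
Every element of $Q$ defines a character of~$H$. Two elements of $\Lambda$ are
\textbf{congruent} if the representations of $H$ on their highest weight spaces
differ by such a character.

The \textbf{Jantzen coefficient} of two distinct weights $\lambda,\mu\in\h^*_+$ is
$$J_{\lambda\mu}=\sum_{(\beta,u)}\det u,$$
where the sum is over the pairs $(\beta,u)\in(\Phi^+\setminus\Phi_M)\times W_M$
with $\langle\lambda,\beta^\vee\rangle\in\Z$ and $us_\beta\lambda=\mu$. Let
$\sim_J$ be the equivalence relation on $\h^*_+$ generated by
$J_{\lambda\mu}\ne0$. We say that $\chi,\chi'\in\Lambda$ are \textbf{Jantzen
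equivalent}, and write $\chi\sim_J\chi'$, if they are congruent and
$\lambda(\chi)\sim_J\lambda(\chi')$.

Finally, we define the parities. For two kinds of simple factor of the Lie
algebra of $G$ we write the corresponding component of $\lambda(\chi)$ in the
standard coordinates.
\begin{itemize}
\item For $\mathfrak{so}(q+2m+1,q)$, with $q,m\ge1$, the component is
  $(x_1,\dots,x_q\mid z_1,\dots,z_m)$. Here $\Phi_M$ is the system $B_m$ on the
  coordinates $z_j$. Call $x_i$ \textbf{relevant} if $x_i\in z_1+\Z$.
\item For $\mathfrak{sp}(q+m,q)$, with $q\ge1$ and $m\ge0$, the component is
  $(x_1,\dots,x_{2q}\mid z_1,\dots,z_m)$. Here $\Phi_M$ consists of the roots
  $\pm(e_{2i-1}-e_{2i})$, for $1\le i\le q$, and the system $C_m$ on the
  coordinates $z_j$. Call $x_i$ \textbf{relevant} if $x_i\in\Z$.
\end{itemize}
Such a factor is \textbf{tight} at $\chi$ if $|x_i|\in\{z_1,\dots,z_m\}$ for every
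relevant $x_i$, or if it is $\mathfrak{sp}(q,q)$ and exactly half of the relevant
coordinates are zero. The \textbf{parity} of $\chi$ at a tight factor is the
number of negative relevant coordinates, modulo~$2$.

\begin{MainTheorem}
Suppose that $G$ is in Harish-Chandra's class and that $\chi,\chi'\in\Lambda$.
\begin{enumerate}
\item The modules $I(\chi)$ and $I(\chi')$ are in the same block if and only if
  $\chi\sim_Jw\chi'$ for some $w\in W_0$.
\item Suppose that $\lambda(\chi)$ is regular, or that the Lie algebra of $G$ has
  no simple factor of type $E_{6(-14)}$, $E_{6(-26)}$, $E_{7(-5)}$,
  $E_{7(-25)}$ or $E_{8(-24)}$. Then $\chi\sim_J\chi'$ if and only if
  \begin{enumerate}
  \item $\chi$ and $\chi'$ are congruent;
  \item $\lambda(\chi')\in W\lambda(\chi)$; and,
  \item $\chi$ and $\chi'$ have the same parity at every tight factor.
  \end{enumerate}
\item Suppose that $\Phi$ is simply laced, that $\lambda(\chi)$ is integral and
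  that \textup{(i)} and \textup{(ii)} hold. Then $I(\chi)$ and $I(\chi')$ are in
  the same block if and only if $\chi\sim_J\chi'$.
\end{enumerate}
\end{MainTheorem}

When (i) and (ii) hold the same factors are tight at $\chi$ and at $\chi'$.
Condition~(iii) is automatic if $\lambda(\chi)$ is regular or if $G$ is
quasi-split.

For linear groups and regular infinitesimal characters the blocks were
determined by Vogan~\cite[\S9.2]{V}. Blocks of non-linear groups at regular
infinitesimal characters appear in the duality theorems of Renard and
Trapa~\cite{RT}, for the metaplectic group, and of Adams and Trapa~\cite{AT}, for
simply laced double covers. The composition series of the principal series in
real rank one are described in~\cite{Co}. Recently, the blocks were identified
for quasi-split groups all of whose non-empty $L$-packets are
singletons~\cite[Theorem~5.2]{gamma}. We know of no earlier classification for
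general groups at singular infinitesimal characters, or for arbitrary non-linear
groups.

The classes of $\sim_J$ on $\h^*_+$ are the blocks of the parabolic category
$\Op$ (Proposition~\ref{O blocks}). These were found by Brundan~\cite{Br} in
type~$A$, by Hu, Xiao and Zhang~\cite{HXZ} in type~$E$, and by Xiao~\cite{X} in
general. For minimal parabolic subgroups the answer is simple enough that we
prove directly the cases which we need.

For the five real forms of type $E$ listed in~(b) we do not give a closed formula
for Jantzen equivalence, and Example~\ref{E6} shows that the conclusion of~(b) can
fail for them. Part~(a) still determines their blocks by a finite calculation in
the root system. At integral infinitesimal characters, part~(c) shows that the
answer can be read from the tables in~\cite{HXZ}.

\section{Jantzen equivalence and the principal series}

This section proves part~(a) of the Main Theorem. Nothing in it depends on the
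classification of real forms.

\subsection{Parameters}
The groups $G$ and $M$ act on $\g$ and $\m$ by inner automorphisms. Hence, every
$\chi\in\Lambda$ is isotypic as a module for $\m\oplus\fa$. Moreover, taking
highest weight spaces is a bijection from $\Lambda$ to the set of irreducible
finite dimensional representations of $H$ with $\Phi_M^+$-dominant differential;
see \cite[Theorem~4.25]{KV}. Each $w\in W_0$ has a representative which preserves
$\ft$ and $\Phi_M^+$. It acts on $\h^*$ as an element of $W$, which we also
call~$w$, and $\lambda(w\chi)=w\lambda(\chi)$.

\begin{Lemma}\label{parameters}
Suppose that $\chi\in\Lambda$.
\begin{enumerate}
\item The map $\chi'\mapsto\lambda(\chi')$ is a bijection from the congruence
  class of $\chi$ to $(\lambda(\chi)+Q)\cap\h^*_+$.
\item Every irreducible $MA$-constituent of $\g\otimes\chi$ is congruent
  to~$\chi$.
\item If $\chi\sim_J\chi'$ and $w\in W_0$ then $w\chi\sim_Jw\chi'$.
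\end{enumerate}
\end{Lemma}

\begin{proof}
Part~(a) follows from the bijection above. As $\chi$ is generated over $\m$ by its
highest weight space, every $H$-constituent of $\g\otimes\chi$ is a twist of that
space by an element of~$Q$. This gives~(b). Finally, $w$ preserves $Q$, normalises
$W_M$ and permutes the reflections outside $W_M$. So $w$ preserves congruence and
$J_{w\lambda,w\mu}=J_{\lambda\mu}$.
\end{proof}

Write $\chi\approx\chi'$ if $\chi\sim_Jw\chi'$ for some $w\in W_0$. By
Lemma~\ref{parameters}(c) this is an equivalence relation.

\subsection{Generalised Verma modules}
Let $\Op$ be the category of finitely generated $\g$-modules which are locally
finite for $\p$ and semisimple for $\m\oplus\fa$. For $\lambda\in\h^*_+$ let
$F(\lambda)$ be the irreducible $(\m\oplus\fa)$-module of highest weight
$\lambda-\rho$, where $\rho$ is half the sum of the positive roots. Set
$\Delta(\lambda)=U(\g)\otimes_{U(\p)}F(\lambda)$ and let $L(\lambda)$ be its simple
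head.

We use the following standard facts; see \cite{RC} or \cite[Chapter~9]{Hu}. Direct
summands of modules with a $\Delta$-filtration have $\Delta$-filtrations, and the
multiplicities in such a filtration are determined by the character. The
projective cover $P(\lambda)$ of $L(\lambda)$ is a direct summand of
\begin{equation}\label{projective}
U(\g)\otimes_{U(\p)}\bigl(U(\n)/\n^kU(\n)\otimes F(\lambda)\bigr)
\end{equation}
for $k\gg0$, and $\Delta(\mu)$ occurs $[\Delta(\mu):L(\lambda)]$ times in a
$\Delta$-filtration of $P(\lambda)$. Consequently, the blocks of $\Op$ are the
classes of the equivalence relation generated by $[\Delta(\mu):L(\lambda)]\ne0$.

Write $\mu<\lambda$ if the restriction of $\lambda-\mu$ to $\fa$ is a non-empty sum
of weights of $\fa$ in~$\n$. The map $(\beta,u)\mapsto(u\beta,u^{-1})$ shows that
$J_{\lambda\mu}=J_{\mu\lambda}$. If this integer is non-zero then $\mu<\lambda$ or
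$\lambda<\mu$. Jantzen's sum formula~\cite{J} (see also \cite[\S4]{HX}) says that
$\Delta(\lambda)$ has a finite filtration
$\Delta(\lambda)\supset\Delta^1(\lambda)\supseteq\Delta^2(\lambda)\supseteq\cdots$,
with $\Delta(\lambda)/\Delta^1(\lambda)=L(\lambda)$, such that
\begin{equation}\label{sum formula}
\sum_{i>0}[\Delta^i(\lambda)]=\sum_{\mu<\lambda}J_{\lambda\mu}[\Delta(\mu)]
\end{equation}
in the Grothendieck group of $\Op$.

The next result is known~\cite{X}. The argument is that of Lyle and
Mathas~\cite{LM}, which Mathas and Soriano~\cite[\S2]{MS} give for
quasi-hereditary algebras in general.

\begin{Proposition}\label{O blocks}
Suppose that $\lambda,\mu\in\h^*_+$. Then $L(\lambda)$ and $L(\mu)$ are in the same
block of $\Op$ if and only if $\lambda\sim_J\mu$.
\end{Proposition}

\begin{proof}
The left hand side of \eqref{sum formula} lies in the block of $L(\lambda)$ and
the classes $[\Delta(\mu)]$ are linearly independent. So $L(\mu)$ is in this block
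if $\mu<\lambda$ and $J_{\lambda\mu}\ne0$.

Conversely, let $L(\mu)$ be a composition factor of $\Delta(\lambda)$, with
$\mu\ne\lambda$. Then $L(\mu)$ occurs in the left hand side of
\eqref{sum formula}, so it is a composition factor of some $\Delta(\nu)$ with
$\nu<\lambda$ and $J_{\lambda\nu}\ne0$. As $W\lambda$ is finite, induction gives
$\lambda\sim_J\nu\sim_J\mu$.
\end{proof}

We need a version of this which remembers the action of the group~$M$. Let
$\mathcal O'$ be the category of $(\g,M)$-modules of finite length which are
locally finite for~$\p$. We do not require $\fa$ to act semisimply. Let $\delta$
be the character $p\mapsto|\det(\operatorname{Ad}p|_\n)|^{1/2}$ of~$P$. For a finite
dimensional $P$-module $E$ define
$$D(E)=U(\g)\otimes_{U(\p)}(E\otimes\delta)^*.$$
For $\chi\in\Lambda$ the module $D(\chi)$ has a simple head $S(\chi)$ in
$\mathcal O'$. These are all of the simple objects of $\mathcal O'$, and their
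formal $MA$-characters are linearly independent.

As $\g$-modules, $D(\chi)$ and $S(\chi)$ are direct sums of copies of
$\Delta(\lambda(\chi)^*)$ and $L(\lambda(\chi)^*)$, respectively. Here
$\lambda^*=-w_M\lambda$, where $w_M$ is the longest element of $W_M$. It is
immediate from the definition that $J_{\lambda^*\mu^*}=J_{\lambda\mu}$.

\begin{Lemma}\label{O' blocks}\leavevmode
\begin{enumerate}
\item If $S(\chi')$ is a composition factor of $D(\chi)$ then $\chi'\sim_J\chi$.
\item Every module in $\mathcal O'$ is a direct sum $\bigoplus_CY_C$ over the
  Jantzen equivalence classes $C\subseteq\Lambda$, where the composition factors
  of $Y_C$ are of the form $S(\chi)$ with $\chi\in C$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Part~(a) follows from Lemma~\ref{parameters}(b) and Proposition~\ref{O blocks}.

For~(b), first sort the $MA$-constituents of the module into congruence classes.
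By Lemma~\ref{parameters}(b) this is a decomposition in $\mathcal O'$, so we may
assume that only one class occurs. Next, the nilpotent part of the action of an
element of $\fa$ is a $\g$-endomorphism, so it vanishes on any extension of two
non-isomorphic simple $\g$-modules. Such an extension therefore belongs to~$\Op$.
Hence, our module decomposes as a $\g$-module according to the blocks of $\Op$.
The summands are $M$-stable because twisting by $M$ fixes every $L(\lambda)$. Now
apply Proposition~\ref{O blocks}.
\end{proof}

\subsection{Jacquet modules}
The \textbf{Jacquet module} of a Harish-Chandra module $X$ is
$\Jac(X)=\bigcup_k(X/\n^kX)^*$. Its space of $\n$-invariants is $(X/\n X)^*$.

\begin{Theorem}[Casselman \cite{Ca}, Hecht and Schmid \cite{HS}]\label{Jacquet}
\leavevmode
\begin{enumerate}
\item $\Jac$ is an exact contravariant functor from Harish-Chandra modules to
  $\mathcal O'$, and $X/\n X\ne0$ if $X\ne0$.
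\item There is a natural isomorphism
  $\Hom_{\g,K}(X,I(\chi))\cong\Hom_{MA}(X/\n X,\chi\otimes\delta)$. In particular,
  every irreducible Harish-Chandra module embeds in some $I(\chi)$.
\item The modules $\Jac(I(\chi))$ and $\bigoplus_{w\in W_0}D(w\chi)$ have the same
  formal $MA$-character, and hence the same composition factors.
\end{enumerate}
\end{Theorem}

Part~(c) is Osborne's character identity, proved in~\cite{HS}, combined with the
formula for the character of a principal series. The same formula shows that
$I(\chi)$ and $I(w\chi)$ have the same composition factors, for $w\in W_0$.

\begin{Proposition}\label{separation}
Suppose that a composition factor of $I(\chi)$ is in the same block as a
composition factor of $I(\chi')$. Then $\chi\approx\chi'$.
\end{Proposition}

\begin{proof}
Let $X$ be a composition factor of $I(\chi)$. By Theorem~\ref{Jacquet} and
Lemma~\ref{O' blocks}(a), $\Jac(X)$ is non-zero and each of its composition
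factors $S(\psi)$ satisfies $\psi\approx\chi$. So the $\approx$-class of $\chi$
depends only on~$X$. Call it the class of~$X$. We have to show that an extension
$0\to X\to V\to Y\to0$ splits if $X$ and $Y$ are irreducible of different classes.

By Lemma~\ref{O' blocks}(b) the sequence $0\to\Jac(Y)\to\Jac(V)\to\Jac(X)\to0$
splits. Taking $\n$-invariants and dualising, $X/\n X\to V/\n V$ is a split
injection of $MA$-modules. Hence, by Theorem~\ref{Jacquet}(b), an embedding
$X\to I(\psi)$ extends to a map $V\to I(\psi)$. This map is not injective, since
$Y$ is not a composition factor of $I(\psi)$. Its kernel is therefore a complement
to~$X$ in~$V$.
\end{proof}

\subsection{Deforming the projection onto a block}
For a finite dimensional $P$-module $E$ let $I(E)$ be the space of $K$-finite
smooth functions $f\colon G\to E$ such that $f(pg)=\delta(p)\,p\cdot f(g)$, with
$(\g,K)$ acting by right translation. The functor $I$ is exact.

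Set $R=\C[[t]]$ and $\F=\C((t))$. Given $\xi\in\fa^*$, twist $E$ by the character
$e^{t\xi}$ of~$A$. Restricting functions to $K$, we obtain an action of $(\g,K)$ on
$I(E)_R=I(E)\otimes R$. The action of $K$ is independent of $t$ and the action of
$\g$ is polynomial in~$t$. The same twist gives a $\g$-module $D(E)_R$, which is
free over $R$ and reduces to $D(E)$ modulo~$t$.

Let $B$ be a block. Projection onto $B$ is an endomorphism of the identity functor
on Harish-Chandra modules, so it acts compatibly on the modules
$I(E)_R/t^kI(E)_R$. The $K$-isotypic components of $I(E)_R$ have finite rank
over~$R$, so in the limit we obtain an $R$-linear idempotent endomorphism $e_B$ of
$I(E)_R$. It is natural in~$E$.

\begin{Lemma}\label{one block}
Suppose that $\chi\in\Lambda$. Then all of the composition factors of $I(\chi)$ are
in the same block.
\end{Lemma}

\begin{proof}
Generic unitary principal series are irreducible by Bruhat's theorem~\cite{Bh}.
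So we can choose $\xi$ such that $I(\chi\otimes e^\xi)$ is irreducible. Let $\pi$
be the projection of $I(\chi)$ onto a finite sum of $K$-isotypic components. The
operators $\pi uk\pi$, for $u\in U(\g)$ and $k\in K$, are polynomial in~$t$. At
$t=1$ they span $\End_\C(\pi I(\chi))$ by the density theorem, so they span
$\End_\F(\pi I(\chi)\otimes\F)$ over~$\F$. Hence, $e_B$ is a scalar on
$\pi I(\chi)_R$. As $\pi$ is arbitrary, $e_B$ is $0$ or $1$ on $I(\chi)_R$.
\end{proof}

The next lemma is the key step.

\begin{Lemma}\label{transfer}
Let $B$ be a block and let $E$ be a finite dimensional $P$-module whose
composition factors $\chi_1,\dots,\chi_l$ are all congruent. Then
$D(E)=D_1\oplus D_0$ as a $\g$-module, where $D_1$ is filtered by the modules
$D(\chi_i)$ with $I(\chi_i)$ in~$B$, and $D_0$ is filtered by the other
modules~$D(\chi_i)$.
\end{Lemma}

\begin{proof}
Choose $\xi\in\fa^*$ with stabiliser $W_M$ in~$W$. The module $I(E)_R$ is filtered
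by the modules $I(\chi_i)_R$, and the centre $Z(\g)$ of $U(\g)$ acts on
$I(\chi_i)_R$ by the infinitesimal character $\lambda(\chi_i)+t\xi$. Suppose that
two of these characters coincide. Then $w\xi=\xi$ and
$w\lambda(\chi_i)=\lambda(\chi_j)$ for some $w\in W$. So $w\in W_M$, which forces
$\lambda(\chi_i)=\lambda(\chi_j)$ and hence $\chi_i=\chi_j$ by
Lemma~\ref{parameters}(a).

By Lemma~\ref{one block}, $e_B$ acts on $I(\chi_i)_R$ as $\varepsilon_i$, where
$\varepsilon_i=1$ if $I(\chi_i)$ is in $B$ and $\varepsilon_i=0$ otherwise. As
$e_B$ is an idempotent, it follows that it is $0$ or $1$ on each generalised
eigenspace of $Z(\g)$ in $I(E)_R\otimes_R\F$. The projections onto these
eigenspaces are given by elements of $Z(\g)\otimes\F$. Therefore,
$$e_B=t^{-k}y\quad\text{on }I(E)_R,$$
for some $y\in Z(\g)\otimes R$ and $k\ge0$.

Let $u\mapsto u'$ be the anti-automorphism of $U(\g)$ which is $-1$ on~$\g$. There
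is a well-known $\g$-invariant pairing $D(E)_R\times I(E)_R\to R$ given by
$$\langle u\otimes\varphi,f\rangle=\varphi\bigl((u'f)(1)\bigr).$$
Modulo $t$, no non-zero element of $D(E)$ is orthogonal to $I(E)$. Indeed, the
$K$-finite functions are dense among the smooth ones, and a smooth function can
have any finite jet at~$1$ along the unipotent subgroup opposite to~$N$. By
induction on $k$, if $v\in D(E)_R$ and $\langle v,I(E)_R\rangle\subseteq t^kR$ then
$v\in t^kD(E)_R$.

Now $\langle y'v,f\rangle=t^k\langle v,e_Bf\rangle$ for all $v$ and~$f$. Hence,
$t^{-k}y'$ preserves $D(E)_R$. It is adjoint to $e_B$, so it is an idempotent. It
preserves the filtration of $D(E)_R$ by the modules $D(\chi_i)_R$, because these
are free over~$R$, and it acts on $D(\chi_i)_R$ as $\varepsilon_i$. Let $D_1$ and
$D_0$ be the image and the kernel of its reduction modulo~$t$.
\end{proof}

\begin{Proposition}\label{blocks}
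Suppose that $\chi,\chi'\in\Lambda$. Then $I(\chi)$ and $I(\chi')$ are in the same
block if and only if $\chi\approx\chi'$.
\end{Proposition}

\begin{proof}
One direction is Proposition~\ref{separation}. For the other, $I(\chi')$ and
$I(w\chi')$ have the same composition factors, so we may assume that
$\chi\sim_J\chi'$. By Proposition~\ref{O blocks} and Lemma~\ref{parameters}(a) it
is enough to treat the case where $\chi$ and $\chi'$ are congruent and
$[\Delta(\mu):L(\lambda)]\ne0$, for $\lambda=\lambda(\chi)^*$ and
$\mu=\lambda(\chi')^*$.

Take $k\gg0$ and define the $P$-module $E$ by
$$(E\otimes\delta)^*=U(\n)/\n^kU(\n)\otimes(\chi\otimes\delta)^*.$$
The composition factors of $E$ are congruent to $\chi$ by
Lemma~\ref{parameters}(b), and $P(\lambda)$ is a direct summand of $D(E)$
by~\eqref{projective}. Apply Lemma~\ref{transfer} to the block $B$ of $I(\chi)$.
By the Krull--Schmidt theorem, $P(\lambda)$ is isomorphic to a direct summand of
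$D_1$ or of~$D_0$. Both $\Delta(\lambda)$ and $\Delta(\mu)$ occur in a
$\Delta$-filtration of $P(\lambda)$, so they both occur in $D_1$ or both occur
in~$D_0$. Congruent parameters are determined by their weights, so $I(\chi')$ is
in~$B$.
\end{proof}

\section{Combinatorics of Jantzen equivalence for real groups}

It remains to compute Jantzen equivalence. This is a problem about root systems.

\subsection{The Jantzen graph}
Let $\Psi$ be a root system with a subsystem $\Psi_0$, and let $\lambda$ be an
integral weight for~$\Psi$. A weight in $W(\Psi)\lambda$ is \textbf{admissible} if
it is not orthogonal to any root in~$\Psi_0$. The vertices of the \textbf{Jantzen
graph} $\Gamma=\Gamma(\Psi,\Psi_0,\lambda)$ are the $W(\Psi_0)$-orbits of
admissible weights. Two distinct vertices, represented by $\mu$ and $\nu$, are
joined if $\sum\det u\ne0$, where the sum is over the reflections $s\in W(\Psi)$
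and the elements $u\in W(\Psi_0)$ with $us\mu=\nu$.

Since $u$ is determined by $s$, two vertices are joined whenever an odd number of
reflections take $\mu$ into $W(\Psi_0)\nu$. If $\Psi$ is a product then $\Gamma$ is
the Cartesian product of the graphs of its factors.

We apply this with $\lambda=\lambda(\chi)$, $\Psi_0=\Phi_M$ and
$\Psi=\{\beta\in\Phi\mid\langle\lambda,\beta^\vee\rangle\in\Z\}$. Recall that
$W(\Psi)=\{w\in W\mid w\lambda\in\lambda+Q\}$. So, by Lemma~\ref{parameters}(a),
the vertices of $\Gamma$ are the parameters $\chi'$ satisfying conditions (i) and
(ii) of the Main Theorem. The connected components are the Jantzen equivalence
classes.

\begin{Lemma}\label{easy}
The graph $\Gamma(\Psi,\Psi_0,\lambda)$ is connected if $\Psi_0$ is empty or if
$\Psi$ is of type~$A$. The graph $\Gamma(\Psi,\Phi_M,\lambda(\chi))$ is connected
if $\lambda(\chi)$ is regular.
\end{Lemma}

\begin{proof}
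A reflection which moves $\mu$ is determined by the image of~$\mu$. This deals
with $\Psi_0=\emptyset$.

In type $A$ the subsystem $\Psi_0$ partitions the coordinates. A vertex is a
$0$--$1$ matrix, with prescribed row and column sums, which records the values
that occur in each part. By Ryser's theorem~\cite{Ry} any two such matrices are
connected by interchanges of $2\times2$ submatrices. Each interchange is realised
by exactly one transposition.

Finally, let $\mu$ be regular and suppose that $s'\mu\in W_Ms\mu$, for reflections
$s,s'\notin W_M$. Then $s's\in W_M$. If $\xi\in\fa^*$ has stabiliser $W_M$ then
$s\xi=s'\xi\ne\xi$, so $s=s'$. Hence, every reflection outside $W_M$ gives an edge.
\end{proof}

\subsection{Classical root systems}
We need the following four pairs $(\Psi,\Psi_0)$.
$$\begin{array}{llll}
(\mathrm B)  & \Psi=B_n,& \Psi_0=B_m,& m\ge1;\\
(\mathrm C)  & \Psi=C_n,& \Psi_0=A_1^r\times C_m,& n=2r+m;\\
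(\mathrm D)  & \Psi=D_n,& \Psi_0=D_m,& m\ge2;\\
(\mathrm D') & \Psi=D_n,& \Psi_0=A_1^r,& n\in\{2r,2r+1\},\ m=0.
\end{array}$$
The roots of $A_1^r$ are $\pm(e_{2i-1}-e_{2i})$, for $1\le i\le r$. Write weights
as $\mu=(x_1,\dots,x_{n-m}\mid z_1,\dots,z_m)$ and set
$Z=Z(\mu)=\{|z_1|,\dots,|z_m|\}$. The \textbf{cells} of $\mu$ are the $r$ pairs
$\{x_{2i-1},x_{2i}\}$ together with the remaining $x_i$, taken singly. In cases
(B) and (D) there are no pairs.

Thus, $\mu$ is admissible if the entries of each pair are distinct, $Z$ has $m$
elements and, in cases (B) and (C), $0\notin Z$. To \textbf{flip} a coordinate is
to change its sign.

\begin{Lemma}\label{edges}
Suppose that a reflection takes an admissible weight $\mu$ to an admissible weight
which represents a different vertex. Then the two vertices are joined, with one
exception. In cases \textup{(B)} and \textup{(C)}, the vertex obtained by flipping
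a single coordinate $x_a$ is not joined to $\mu$ if exactly one of the following
holds: $|x_a|\in Z$; or, $x_a$ is paired with~$0$.
\end{Lemma}

\begin{proof}
The root of the reflection is not in $\Psi_0$, so it involves one or two cells.
The reflection changes the sum of the entries in these cells and in no others.
So all reflections which give the same vertex involve the same cells.

Suppose that two cells are involved, so that the root is $e_a\pm e_b$. The changes
in the two sums determine the sign, and the entries which leave the cells
determine $a$ and~$b$. So the reflection is unique.

Suppose that one cell is involved and that $Z$ changes. Then $(x_a,z_j)$ is
replaced by $\pm(z_j,x_a)$, and $a$ and $j$ are determined as before. If
$z_j\ne0$ the new entry of the cell determines the sign. If $z_j=0$ we are in
case~(D) and the new set $Z$ does not contain~$0$, so the two signs give different
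vertices. Again the reflection is unique.

Finally, suppose that one cell is involved and that $Z$ does not change. There
are three possibilities. The reflection flips $x_a$ alone; or it flips $x_a$ and
$z_j$, where $|z_j|=|x_a|$; or it replaces a pair $(x_a,x_b)$ by $(-x_b,-x_a)$.
Only the second occurs in case~(D) and only the third in case~(D$'$), so there the
reflection is unique. In the other cases the first two give the same vertex, and
the third gives this vertex too exactly when $x_b=0$. Relative to the first, the
second and the third each contribute $\det u=-1$. So the sum vanishes precisely
when just one of them is present.
\end{proof}

Call an operation on admissible weights \textbf{allowed} if it preserves the
connected component. If $|x_a|\notin Z$, and $x_a\ne0$ in cases (B) and (C), then
at least one of the two reflections which exchange $x_a$ and $\pm z_j$ gives an
admissible weight. This exchange is allowed by Lemma~\ref{edges}. Therefore,
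\begin{equation}\label{same Z}
\text{if $\mu,\nu$ are admissible then $\mu$ is connected to some $\mu'$ with
$Z(\mu')=Z(\nu)$.}
\end{equation}

In cases (B) and (C) say that $\mu$ is \textbf{tight} if $|x_i|\in Z$ for all~$i$,
or if $m=0$ and every pair contains~$0$. The first condition says that the
coordinates of $\mu$ have exactly $m$ different absolute values, and the second
that exactly $r$ of them are zero. So tightness is a property of $\lambda$. The
\textbf{parity} of $\mu$ is the number of negative $x_i$ modulo~$2$.

\begin{Lemma}\label{parity}
If $\lambda$ is tight then parity is constant on the components of~$\Gamma$.
\end{Lemma}

\begin{proof}
The set $Z$ cannot change, and no flip of a single coordinate is an edge by
Lemma~\ref{edges}. So each edge replaces some $(x_a,x_b)$ by $\pm(x_b,x_a)$. Both
entries are non-zero. This is clear if $|x_i|\in Z$ for all~$i$. If every pair
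contains $0$ then moving a zero into another pair is not admissible, and negating
a pair is a single flip. Hence, the parity does not change.
\end{proof}

\begin{Lemma}\label{BD}
In case \textup{(D)} the graph $\Gamma$ is connected. In case \textup{(B)} it is
connected if $\lambda$ is not tight, and if $\lambda$ is tight then any two
vertices of the same parity are connected.
\end{Lemma}

\begin{proof}
By \eqref{same Z} we need only compare weights with the same set~$Z$. By
Lemma~\ref{edges} we are allowed to permute the $x_i$ and to flip an even number
of them. This settles the tight case. In case (B), if $\lambda$ is not tight then
some $|x_a|$ is not in $Z$, and flipping $x_a$ is either trivial or an edge.

In case (D) it is enough to show that, for each $a$, we are allowed to flip $x_a$
together with some~$z_j$. If $|x_a|=|z_j|$ this is either trivial or a reflection.
If $|x_a|\notin Z$ it is the product of the two reflections which exchange $x_a$
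and $\pm z_j$, and the intermediate weight is admissible.
\end{proof}

The other two cases take more work because a pair of the form $\{a,-a\}$ does not
stay admissible when one entry is flipped. Call such a pair a \textbf{loop}, and
call all other cells \textbf{free}.

\begin{Proposition}\label{CD}
In case \textup{(D$'$)} the graph $\Gamma$ is connected. In case \textup{(C)} it is
connected if $\lambda$ is not tight, and if $\lambda$ is tight then any two
vertices of the same parity are connected.
\end{Proposition}

\begin{proof}
Write $|C|$ for the set of absolute values of the entries of a cell~$C$.

We first flip coordinates in free cells. Let $C\ne C'$ be free cells and take
$x\in C$ and $x'\in C'$. Flipping both $x$ and $x'$ is a product of two commuting
reflections. It is allowed if $|x|=|x'|$, because then one of these reflections
fixes the weight. It is also allowed if $|x|\notin|C'|$ and $|x'|\notin|C|$,
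because then the intermediate weight is admissible. One of these conditions holds
for some choice of $x$ and $x'$, and in case~(C) we can choose both to be non-zero.
By Lemma~\ref{edges}, flipping both entries of a pair is allowed in case~(D$'$),
and it is allowed in case~(C) if they are non-zero. Consequently, in case~(D$'$)
we may flip any even number of coordinates in free cells. In case~(C) we may flip
any even number of non-zero coordinates in free cells.

Next, call $\mu$ \textbf{reduced} if, whenever $\{a,-a\}$ is a loop, $|a|\in|C|$ for
every cell~$C$. If $\{a,-a\}$ is a loop and $|a|\notin|C|$ then exchanging $a$ with
an entry of $C$ is allowed, and it lowers the number of loops. So, using
\eqref{same Z} and Lemma~\ref{parity}, it is enough to compare reduced weights
$\mu$ and $\nu$ with $Z(\mu)=Z(\nu)$.

Let $b$ be the number of cells. A reduced weight has a loop $\{a,-a\}$ only if
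$|a|$ occurs more than $b$ times among the $|x_i|$. If it occurs $b+c$ times then
there are exactly $c$ such loops. Hence, $\mu$ and $\nu$ have the same multiset of
loops, and the same multiset of absolute values in their free cells. So by
flipping non-zero coordinates in free cells of $\mu$ we reach a weight $\mu'$
whose $x$-coordinates are a permutation of those of~$\nu$. By Ryser's theorem and
Lemma~\ref{edges}, $\mu'$ is connected to~$\nu$. It remains to connect $\mu$
to~$\mu'$.

In case~(D$'$) the weights $\mu$ and $\mu'$ are conjugate under $W(D_n)$. So the
number of flips is even, or else there is a zero coordinate which we can use to
make it even. In case~(C) the number of flips is even if $\mu$ and $\nu$ have the
same parity. We are left with case~(C), where $\mu$ is reduced, is not tight and
has a free cell. We have to show that some non-zero coordinate in a free cell can
be flipped by itself.

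Suppose that $\mu$ has no zero coordinate. Then $|x_i|\notin Z$ for some~$i$. As
$\mu$ is reduced, this absolute value occurs in a free cell, and flipping that
entry is an edge by Lemma~\ref{edges}.

Suppose that $\mu$ has a pair $\{x,0\}$ and that $m\ge1$. If $|x|\in Z$ then
flipping $x$ is an edge. If $|x|\notin Z$ then we use the path
$$(x,0\mid z_1)\longrightarrow(z_1,0\mid x)\longrightarrow(-x,0\mid -z_1).$$

Finally, suppose that $\mu$ has a pair $\{x,0\}$ and that $m=0$. As $\mu$ is not
tight, some pair does not contain~$0$. If this pair is free then flipping one of
its entries is an edge. If it is a loop then it is $\{x,-x\}$, because $\mu$ is
reduced, and we use the path
$$(x,0;\,x,-x)\longrightarrow(x,-x;\,0,-x)\longrightarrow(0,-x;\,x,-x).$$
Here the first step is the reflection in $e_2+e_3$ and the second is the
reflection in $e_1-e_3$.
\end{proof}

\subsection{The rank one form of $F_4$}
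For $F_{4(-20)}$ the system $\Phi_M=B_3$ consists of the roots orthogonal to the
short root~$e_1$.

\begin{Lemma}\label{F4}
The graph $\Gamma(F_4,B_3,\lambda)$ is connected.
\end{Lemma}

\begin{proof}
Let $\Sigma$ be the set of roots orthogonal to $\lambda$ and let short roots have
length~$1$. Send $w\lambda$ to $\beta=w^{-1}e_1$. This identifies the vertices with
the $W(\Sigma)$-orbits of short roots which are orthogonal to no root of $\Sigma$,
and so with the short roots which are strictly positive on~$\Sigma^+$. Two distinct
short roots are exchanged by a unique reflection, unless their inner product is
$-\frac12$, when there is none. So $\beta$ and $\beta'$ are joined if
$$d(\beta,\beta')=\#\{\beta''\in W(\Sigma)\beta'\mid(\beta,\beta'')\ne-\tfrac12\}$$
is odd.

The simple roots of $\Sigma$ form a subdiagram of the diagram of~$F_4$. Suppose that
two of them, $\gamma$ and $\gamma'$, are adjacent. If $\gamma$ is long then
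$\gamma+\gamma'$ or $\gamma+2\gamma'$ is a long root whose inner product with
$\beta$ is at least~$2$, which is impossible. If both are short then
$(\beta,\gamma+\gamma')\ge1$, so $\beta=\gamma+\gamma'$ and there is only one vertex.
The case $\Sigma=\emptyset$ is covered by Lemma~\ref{easy}. Up to conjugacy three
cases remain.

If $\Sigma^+=\{e_1\}$ the vertices are $e_1$ and the roots
$\beta'=\frac12(1,\pm1,\pm1,\pm1)$, and $d(e_1,\beta')=1$. If $\Sigma^+=\{e_1+e_2\}$
the vertices are $e_1$, $e_2$ and the roots $\beta'=\frac12(1,1,\pm1,\pm1)$, and
$d(e_1,\beta')=d(e_2,\beta')=1$. If $\Sigma^+=\{e_1+e_2,e_3\}$ there are two vertices,
$\frac12(1,1,1,\pm1)$. The four inner products are $\frac12,0,-\frac12$ and $-1$, so
$d=3$.
\end{proof}

\subsection{The Main Theorem}
We can now put the pieces together.

\begin{proof}[Proof of the Main Theorem]
Part~(a) is Proposition~\ref{blocks}.

For~(b) we must find the components of $\Gamma(\Psi,\Phi_M,\lambda)$, where
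$\lambda=\lambda(\chi)$ and $\Psi$ is its integral root system. If $\lambda$ is
regular then the graph is connected by Lemma~\ref{easy}. In this case a tight
factor has no relevant coordinates, so (iii) is automatic.

In general, the graph is a product over the simple factors of the Lie algebra
of~$G$, so we may assume that there is only one factor. If it is compact there is
a single vertex. If it is quasi-split, which includes the complex case, then
$\Phi_M=\emptyset$. If it is $\mathfrak{su}(p,q)$ or $\mathfrak{sl}(n,\mathbb H)$
then $\Psi$ is a product of systems of type~$A$. In these cases the graph is
connected by Lemma~\ref{easy}.

For the other classical forms, sort the coordinates of $\lambda$ by their classes
in $\C/\Z$, up to sign. Then $\Psi$ is a product with one factor for each class.
All factors are of type~$A$ except those for $\Z$ and $\frac12+\Z$. These two are of
types $B$ and $B$ when $\Phi=B_n$, of types $C$ and $D$ when $\Phi=C_n$, and of
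types $D$ and $D$ when $\Phi=D_n$. By Lemma~\ref{easy} we may ignore the factors
of type $A$ and the factors which do not meet~$\Phi_M$. This leaves the following.
\begin{itemize}
\item For $\mathfrak{so}(p,q)$ with $p+q$ odd, case (B) on the relevant coordinates
  and the~$z_j$.
\item For $\mathfrak{sp}(p,q)$, case (C) on the relevant coordinates and the~$z_j$,
  and case (D$'$) on the coordinates in $\frac12+\Z$.
\item For $\mathfrak{so}(p,q)$ with $p+q$ even, case (D).
\item For $\mathfrak{so}^*(2n)$, at most two copies of case (D$'$).
\end{itemize}
The definitions of tightness and parity agree with those in the introduction. So
(b) follows from Lemma~\ref{parity}, Lemma~\ref{BD} and Proposition~\ref{CD}.

The only other form to consider is $F_{4(-20)}$. Write
$\lambda=(x\mid z_1,z_2,z_3)$, where the $z_j$ all lie in $\Z$ or all lie in
$\frac12+\Z$. If $x\in z_1+\Z$ then $\Psi=F_4$ and Lemma~\ref{F4} applies. Otherwise,
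$\Psi$ is $\Phi_M$ or $\Phi_M\times A_1$ and Lemma~\ref{easy} applies. This
proves~(b).

For~(c), by part~(a) it is enough to show that $w\mu\sim_J\mu$ for all integral
$\mu\in\h^*_+$ and all $w\in W_0$. We may assume that $w$ is the reflection in a
simple restricted root~$\alpha$. Then $w$ belongs to the Weyl group of the system
$\Phi_\alpha$ of roots which restrict to multiples of~$\alpha$. This is the root
system of a Levi subgroup with one non-compact simple factor, of real rank one. As
$\Phi$ is simply laced, that factor is $\mathfrak{su}(k,1)$ or
$\mathfrak{so}(2k+1,1)$. So $\Gamma(\Phi_\alpha,\Phi_M,\mu)$ is connected, by the
proof of~(b). Two vertices of this graph differ on $\fa$ by a multiple of~$\alpha$,
so only roots in $\Phi_\alpha$ contribute to their Jantzen coefficient for~$\Phi$.
Hence, $w\mu\sim_J\mu$.
\end{proof}

We end with two examples in which conditions (i) and (ii) hold and yet the
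principal series are in different blocks.

\begin{Example}
Let $G=\mathrm{Sp}(3,1)$ and consider the infinitesimal character $(2,2,1,1)$.
There are four parameters with this infinitesimal character, and they are all
congruent. They have $(z_1,z_2)=(2,1)$, and $(x_1,x_2)$ is one of
$$(2,1),\qquad(-1,-2),\qquad(2,-1),\qquad(1,-2).$$
The only simple factor is tight. The non-trivial element of $W_0$ sends $(x_1,x_2)$
to $(-x_2,-x_1)$, so it preserves parity. Hence, there are exactly two blocks, one
for the first two parameters and one for the last two.\hfill$\Diamond$
\end{Example}

\begin{Example}\label{E6}
Let $G$ be connected of type $E_{6(-26)}$, so that $\Phi_M=D_4$ and
$W_0\cong\mathfrak S_3$. Suppose that $\lambda(\chi)$ is integral and that the roots
orthogonal to it form a system $\Sigma$ of type~$A_2$. The cosets of $W_M$ in $W$
correspond to the ordered triples of weights of the $27$-dimensional representation
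which sum to zero, and $W_0$ reorders the triples. The vertices of $\Gamma$ are the
$W(\Sigma)$-orbits of those triples which are orthogonal to no root of~$\Sigma$.

Under $\Sigma\times A_2\times A_2$ this representation is
$(3,\bar3,1)\oplus(\bar3,1,3)\oplus(1,3,\bar3)$. The triples which give vertices are
those contained in the first summand and those contained in the second. Each of
these two kinds forms one orbit under $W_0\times W(\Sigma)$. A root takes only the
values $0$ and $\pm1$ on the $27$ weights, so every reflection fixes a member of each
triple. Therefore, no edge joins triples of different kinds. By part~(a) of the
Main Theorem, these parameters give exactly two blocks.\hfill$\Diamond$
\end{Example}

\end{document}
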